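\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{conj}{Conjecture}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\newtheorem{defn}{Definition}[section]

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fo}{{\mathfrak o}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\f}{\varphi}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\Ent}{Ent}
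\DeclareMathOperator{\DF}{DF}
\DeclareMathOperator{\FS}{FS}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title[K-stability modulo almost all primes]{K-stability of polarized manifolds modulo almost all primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(X,L)$ be a polarized manifold over a number field. We show that the K-stability thresholds of its reductions converge to the threshold of the complex manifold, and we characterize the existence of an extremal K\"ahler metric in $c_1(L)$ in terms of these reductions. In particular, a cscK manifold with finite automorphism group has K-stable reduction at all but finitely many primes, as predicted by Odaka.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(X,L)$ be a smooth, geometrically connected polarized variety of dimension $n$ over a number field $F\subset\C$. It extends to a smooth projective scheme with a relatively ample line bundle over a ring $\Lambda=\cO_F[1/N]$. Each maximal ideal $\fp$ of $\Lambda$ thus gives a smooth polarized variety $(X_\fp,L_\fp)$ over the algebraic closure of $\Lambda/\fp$. Up to finitely many $\fp$, these reductions do not depend on the model. This paper relates their stability to the existence of a constant scalar curvature K\"ahler (cscK) metric, or more generally of an extremal metric, in $c_1(L_\C)$.

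We begin with what is known over $\C$. Given a torus $T$ acting on a polarized manifold, let $\sigma_T$ be the infimum of the relative Donaldson--Futaki invariant divided by the reduced $L^1$-norm, taken over all $T$-equivariant test configurations (Definition~\ref{d:sigma}). It is defined in any characteristic, and we write $\sigma$ when $T$ is trivial. Uniform K-stability means $\sigma>0$, and K-semistability means $\sigma\ge0$. The uniform Yau--Tian--Donaldson conjecture was recently established by Trusiani; see \cite{BJ-YTD,DZ} for versions involving more general degenerations.

\begin{thm}[{\cite[Theorems A and C]{Tru}}]\label{t:YTD}
Let $T$ be a maximal torus of automorphisms of a complex polarized manifold. The polarization contains an extremal K\"ahler metric if and only if $\sigma_T>0$.
\end{thm}

In his work on modular heights, Odaka proposed that the metric can also be detected at the finite places.

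\begin{conj}[Arithmetic Yau--Tian--Donaldson conjecture {\cite[Conjecture 3.12]{Oda}}]\label{c:odaka}
Suppose that $(X,L)$ has finite automorphism group. Then $c_1(L_\C)$ contains a cscK metric if and only if, after a finite extension of $F$, there is an integral model such that
\begin{enumerate}
\item[\rm(a)] the reduction is K-stable at all but finitely many primes;
\item[\rm(b)] the reduction is K-semistable at the remaining primes.
\end{enumerate}
\end{conj}

We deal with (a), the part of the conjecture which is independent of the model, and we allow arbitrary automorphism groups. From now on $T$ is a split torus over $F$, possibly trivial, acting faithfully on $X$ with a lift to $L$. We enlarge $N$ so that the action extends over $\Lambda$. Our main result is as follows.

\begin{thm}\label{t:main}
For every $(X,L)$ and $T$ as above,
$$\lim_{\fp}\ \sigma_T(X_\fp,L_\fp)=\sigma_T(X_\C,L_\C),$$
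where the limit is taken as the norm of $\fp$ tends to infinity.
\end{thm}

After a finite extension of $F$ we may take $T$ to be maximal. Theorems~\ref{t:YTD} and~\ref{t:main} then give an arithmetic criterion for extremal metrics.

\begin{cor}\label{c:main}
If $T_\C$ is maximal, the following conditions are equivalent:
\begin{enumerate}
\item[\rm(i)] $c_1(L_\C)$ contains an extremal K\"ahler metric;
\item[\rm(ii)] for some $\delta>0$, one has $\sigma_T(X_\fp,L_\fp)\ge\delta$ for all but finitely many $\fp$;
\item[\rm(iii)] for some $\delta>0$, one has $\sigma_T(X_\fp,L_\fp)\ge\delta$ for infinitely many $\fp$.
\end{enumerate}
In particular, if $(X,L)$ has finite automorphism group and $c_1(L_\C)$ contains a cscK metric, then {\rm(a)} holds for every model.
\end{cor}

\begin{rem}
We do not prove all of Conjecture~\ref{c:odaka}. Condition (b) is a semistable reduction problem, which is not addressed here, and our converse assumes uniform stability, as does Theorem~\ref{t:YTD}. For a K-semistable manifold, Theorem~\ref{t:main} gives $\sigma(X_\fp,L_\fp)\ge-o(1)$. This is an asymptotic form of the conclusion predicted in \cite[Conjecture 3.13]{Oda}.
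\end{rem}

The exceptional primes in Corollary~\ref{c:main} depend on $L$, and not only on $X$.

\begin{prop}\label{p:ruled}
There is a ruled surface $X$ over $\Q$, with finite automorphism group and a cscK metric in every K\"ahler class, such that for each prime $p\equiv3\pmod 8$ some polarization of $X$ has smooth, ample and K-unstable reduction modulo $p$.
\end{prop}

Let us compare Theorem~\ref{t:main} with earlier work. In complex families the cscK condition is very general, by Dervan~\cite{Der}. A statement of that type gives no information on $\operatorname{Spec}\Lambda$, which has only countably many points. In the Fano setting, K-stability is governed by log canonical thresholds, and Blum--Liu~\cite{BL} proved its openness in characteristic zero by approximating them uniformly at a finite level. For log Fano pairs, K-semistability is related to Frobenius invariants of the reductions in~\cite{NV}. For a general polarization, the difficulty is that the test configurations of $X_\fp$ form an unbounded family, need not lift to characteristic zero, and are not known to admit resolutions.

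We show that they lift approximately. Test ideals replace a test configuration of $X_\fp$ by one whose exponent is independent of $\fp$. This is a version in characteristic $p$ of the Demailly approximation used in \cite{BBJ}, and it relies on a global generation argument from \cite{Mus}. The new test configuration does lift, but neither step controls its entropy. We correct the lift by a plurisubharmonic envelope, of the kind attached by Darvas--Zhang~\cite{DZ} to their log discrepancy models. The entropy of this envelope is bounded by a difference of volumes, and volumes can be estimated by reducing modulo $\fp$ again.

The paper is organized as follows. Section~\ref{s:prelim} recalls the non-Archimedean description of K-stability. In Section~\ref{s:proof} we construct the approximate lift and deduce Theorem~\ref{t:main}, Corollary~\ref{c:main} and Proposition~\ref{p:ruled}. Two technical lemmas are proved in the appendix (Section~\ref{s:app}).

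\section{Preliminaries}\label{s:prelim}

In this section $(X,L)$ is a smooth polarized variety over an algebraically closed field, of any characteristic unless stated otherwise. A torus $T$ acts on $(X,L)$, with finite kernel on $X$ and with moment polytope $P$. We put $V=(L^n)$ and $\bar S=-nV^{-1}(K_X\cdot L^{n-1})$. Our references are \cite{BHJ,BJ22,BJ-I}.

\subsection{Test configurations and the Mabuchi functional}
Let $X^{\rm div}$ be the set of valuations $c\cdot\ord_E$, where $E$ is a prime divisor over $X$ and $c\in\Q_{\ge0}$. It is dense in the Berkovich analytification of $X$, and carries the log discrepancy $A\colon X^{\rm div}\to\Q_{\ge0}$. Normal ample test configurations $(\cX,\cL)$, with $\cL$ a $\Q$-line bundle, are in bijection with the set $\cH$ of functions
\begin{equation}\label{e:FS}
\f(v)=\frac1m\max_i\big(\lambda_i-v(s_i)\big),
\end{equation}
where $\lambda_i\in\Z$ and the nonzero sections $s_i\in H^0(X,mL)$ have no common zero. The $T$-equivariant ones form the subset $\cH^T$ for which the $s_i$ can be chosen to be eigenvectors. Uniform limits of elements of $\cH$ are the \emph{continuous psh} functions. They attain their maximum at the trivial valuation.

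Continuous psh functions have mixed Monge--Amp\`ere measures, for which integration by parts and the Cauchy--Schwarz inequality hold \cite{BJ22}. Write $\omega=c_1(L)$, $\omega_\f=\omega+dd^c\f$ and $\MA(\f)=V^{-1}\omega_\f^n$. For a divisor class $H$, set
$$E(\f)=\frac1{(n+1)V}\sum_{j=0}^n\int\f\,\omega_\f^j\wedge\omega^{n-j},\qquad
E^H(\f)=\frac1V\sum_{j=0}^{n-1}\int\f\,H\wedge\omega_\f^j\wedge\omega^{n-1-j},$$
and $R=E^{K_X}$, $J=\sup\f-E$. The functional $E^H$ is nondecreasing when $H$ is nef, and
\begin{equation}\label{e:concave}
E(\psi)-E(\f)=\frac1{(n+1)V}\sum_{j=0}^n\int(\psi-\f)\,\omega_\f^j\wedge\omega_\psi^{n-j}\ \le\ \int(\psi-\f)\MA(\f).
\end{equation}
If $\f$ is defined by a semiample test configuration $(\cX,\cL)$ dominating $X\times\PP^1$, then
\begin{equation}\label{e:inter}
E(\f)=\frac{(\cL^{n+1})}{(n+1)V},\qquad R(\f)=\frac{(K_X\cdot\cL^n)}{V}.
\end{equation}

Suppose that $\MA(\f)$ is supported on a finite subset of $X^{\rm div}$, as is the case for $\f\in\cH$. The \emph{entropy} and the \emph{Mabuchi functional} are then
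$$\Ent(\f)=\int A\,\MA(\f),\qquad M(\f)=\Ent(\f)+R(\f)+\bar S\,E(\f).$$
By \cite[\S7]{BHJ}, the Donaldson--Futaki invariant of $\f\in\cH$ satisfies
\begin{equation}\label{e:DF}
\DF(\f)-M(\f)=V^{-1}\big((\cX_0-\cX_{0,\rm red})\cdot\cL^n\big)\in[0,1].
\end{equation}

\subsection{Filtrations}
By a filtration we mean a decreasing, multiplicative, linearly bounded and $T$-invariant $\R$-filtration $\cF$ of the spaces $H^0(X,mL)$, for $m$ sufficiently divisible. An eigenbasis adapted to $\cF$ has weights $\alpha_i$ and jumping numbers $\lambda_i$. As $m\to\infty$, the points $(\alpha_i/m,\lambda_i/m)$ equidistribute to a probability measure $\nu_\cF$ on $P\times\R$. We set $\vol(\cF)=\int\lambda\,d\nu_\cF$.

This measure can be read on an Okounkov body \cite{BC}. Use the lexicographic valuation defined by local parameters at a $T$-fixed point which are eigenvectors. The weight of an eigensection is then an affine function $\alpha$ of its valuation. Hence $\nu_\cF$ is the image of the normalized Lebesgue measure on the body under $(\alpha,G_\cF)$, where $G_\cF$ is the concave transform of $\cF$. An inclusion $\cF\subset\cG$ implies $G_\cF\le G_\cG$.

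Filtrations and continuous psh functions are related by
\begin{align*}
\FS_m(\cF)(v)&=m^{-1}\max\{\lambda-v(s):0\neq s\in\cF^\lambda H^0(X,mL)\},\\
\cF_\f^\lambda H^0(X,mL)&=\{s: v(s)+m\f(v)\ge\lambda\ \text{ for all }v\in X^{\rm div}\}.
\end{align*}
By \cite{BC,BHJ,BJ-I} one has
\begin{equation}\label{e:vol}
\vol(\cF)=\lim_m E(\FS_m(\cF)),\qquad \vol(\cF_\f)=E(\f).
\end{equation}
For $T$-invariant $\f$ we write $\nu_\f$ and $G_\f$ for the measure and the concave transform of $\cF_\f$.

\subsection{Relative K-stability}
A $T$-equivariant test configuration can be twisted by a cocharacter $\xi$ of $T$. This replaces $\lambda$ by $\lambda+\langle\alpha,\xi\rangle$, and adds the Futaki invariant $\mathrm{Fut}(\xi)$ to both $\DF$ and $M$. The marginal $\nu_P$ of $\nu_\f$ on $P$ is independent of $\f$. Let $\theta$ be the affine function on $P$ such that
$$\int\theta\,d\nu_P=0,\qquad\int\theta(\alpha)\langle\alpha,\xi\rangle\,d\nu_P=-\mathrm{Fut}(\xi)\quad\text{for all }\xi .$$
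Both $P$ and $\theta$ are determined by the characters of $H^0(X,mL)$ for $m\gg0$.

\begin{defn}\label{d:sigma}
The \emph{relative Mabuchi functional} and the \emph{reduced norm} are
$$M_T(\f)=M(\f)+\int\theta(\alpha)\lambda\,d\nu_\f,\qquad
\|\f\|_T=\inf_{\ell\ \text{affine}}\int|\lambda-\ell(\alpha)|\,d\nu_\f .$$
The \emph{K-stability threshold} is
$$\sigma_T(X,L)=\inf\big\{M_T(\f)/\|\f\|_T:\ \f\in\cH^T,\ \|\f\|_T>0\big\}.$$
\end{defn}

Both $M_T$ and $\|\cdot\|_T$ are invariant under twisting and under adding constants. They are homogeneous of degree one under \emph{scaling}, which multiplies all the $\lambda_i$ in \eqref{e:FS} by a positive integer. By \eqref{e:DF}, the threshold is therefore unchanged if $M$ is replaced by $\DF$, that is, if one uses Sz\'ekelyhidi's relative Donaldson--Futaki invariant \cite{Sze}.

\begin{lemma}\label{l:normal}
There is a constant $C_n$, depending only on $n$, such that any $\f\in\cH^T$ with $\|\f\|_T>0$ can be scaled, twisted and translated so that
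$$\sup\f=0,\qquad J(\f)\ge1,\qquad \|\f\|_T\le J(\f)\le C_n\|\f\|_T.$$
\end{lemma}

\begin{proof}
Choose a rational $\ell$ with $\int|\lambda-\ell|\,d\nu_\f\le2\|\f\|_T$. After scaling and twisting, $\ell$ is constant, so that $\int|\lambda-E(\f)|\,d\nu_\f\le4\|\f\|_T$. By \cite[Theorem 7.9]{BHJ} the left-hand side is at least $c_nJ(\f)$, where $c_n>0$ depends only on $n$. Translate so that $\sup\f=0$. Then $\lambda\le0$ on the support of $\nu_\f$, and $\|\f\|_T\le\int|\lambda|\,d\nu_\f=J(\f)$. A further scaling gives $J(\f)\ge1$.
\end{proof}

Thus $\|\cdot\|_T$ is comparable with the infimum of $J$ over all twists, which is the norm used in \cite{Tru}.

\subsection{Two results in characteristic zero}
Here the ground field is $\C$. Let $\cZ\to X\times\PP^1$ be a smooth $T$-equivariant test configuration whose central fibre $\sum b_iE_i$ has simple normal crossing (snc) support. Let $v_i\in X^{\rm div}$ be the restriction of $b_i^{-1}\ord_{E_i}$. Denote by $z$ the coordinate on $\PP^1$, and by
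$$w_v\Big(\sum f_jz^j\Big)=\min_j\big(v(f_j)+j\big)$$
the Gauss extension of $v\in X^{\rm div}$. In any characteristic, $w_v$ is divisorial with log discrepancy $A(v)+1$ \cite[\S4]{BHJ}. For $c_i\in\Q$, the function $f(v)=\sum_i c_ib_i\,w_v(E_i)$ is said to be \emph{determined on} $\cZ$. It satisfies $f(v_i)=c_i$.

\begin{prop}\label{p:char0}
Let $f$ be determined on $\cZ$.
\begin{enumerate}
\item[\rm(1)] {\rm\cite{BJ22,Li}} There is a largest continuous psh function $\psi\le f$. It is $T$-invariant, and $\MA(\psi)$ is supported on those $v_i$ for which $\psi(v_i)=f(v_i)$.
\item[\rm(2)] {\rm\cite[Corollary A]{Tru}} There are $\psi_j\in\cH^T$ which converge to $\psi$ for the Darvas metric $d_1$ and satisfy $\Ent(\psi_j)\to\Ent(\psi)$.
\end{enumerate}
\end{prop}

The functionals $E$ and $R$ are $d_1$-continuous. By \cite{BJ-I},
$$d_1(\f,\psi)=\vol(\cF_\f)+\vol(\cF_\psi)-2\vol(\cF_\f\cap\cF_\psi)\ \ge\ \|G_\f-G_\psi\|_{L^1}.$$
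In (2) we therefore also have $M_T(\psi_j)\to M_T(\psi)$ and $\|\psi_j\|_T\to\|\psi\|_T$.

\section{Proof of Theorem~\ref{t:main} and Corollary~\ref{c:main}}\label{s:proof}

We return to the setting of the introduction. Fix $h\ge1$ such that, on every fibre of the model, $hL$ is very ample and $hL\pm K_X$ are globally generated. Put
$$c=(n+1)h+1,\qquad \theta_0=\max_P|\bar S+\theta|.$$
The data $V,\bar S,P,\theta$ are the same on all fibres. The theorem will follow from the next statement.

\begin{prop}[Approximate lifting]\label{p:lift}
Let $B,\varepsilon>0$. For all but finitely many $\fp$ the following holds. If $\f\in\cH^T(X_\fp)$ satisfies
$$\sup\f=0,\qquad J(\f)\ge1,\qquad\Ent(\f)\le BJ(\f),$$
then there is $\tilde\f\in\cH^T(X_\C)$ such that
$$M_T(\tilde\f)\le M_T(\f)+\varepsilon J(\f),\qquad\big|\,\|\tilde\f\|_T-\|\f\|_T\big|\le\varepsilon J(\f).$$
\end{prop}

\subsection{Bounding the exponent}

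\begin{lemma}\label{l:test}
Let $\f\in\cH^T(X_\fp)$ with $\sup\f=0$, and let $l>c$. There are an eigenbasis $(\bar s_i)$ of $H^0(X_\fp,lL)$ and integers $\lambda_i\le0$ such that $\f_1=l^{-1}\max_i(\lambda_i-v(\bar s_i))$ satisfies
\begin{equation}\label{e:demailly}
\f\le\f_1\le\f+\frac{A+1-c\f}{l}\qquad\text{on }X_\fp^{\rm div}.
\end{equation}
\end{lemma}

\begin{proof}
Put $m=l-c$ and $W=X_\fp\times\mathbb A^1$. Write $\f=r^{-1}\max_j(\mu_j-v(u_j))$, with eigensections $u_j$ of $rL$ and integers $\mu_j\le0$. The sections $z^{-\mu_j}u_j$ generate $\fa\otimes\cO(rL)$ for an ideal $\fa\subset\cO_W$. This ideal is $T\times\mathbb G_m$-invariant, contains a power of $z$, and satisfies $w_v(\fa)=-r\f(v)$.

Let $\fb=\tau(\fa^{m/r})$ be the test ideal. We recall its description from \cite{BMS,Mus}. For every large power $q=p^e$ of the characteristic, with $a=\lceil mq/r\rceil$, it is the smallest ideal such that $\fa^a\subset\fb^{[q]}$. Equivalently,
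\begin{equation}\label{e:trace}
\fb\cdot\omega_W=\Tr\big(\Fr^e_*(\fa^a\cdot\omega_W)\big),
\end{equation}
where $\Tr$ is the iterated Cartier operator. In particular $\fb$ is $T\times\mathbb G_m$-invariant and contains a power of $z$.

We first estimate $w_v(\fb)$. The inclusion $\fa^a\subset\fb^{[q]}$ gives $q\,w_v(\fb)\le a\,w_v(\fa)$. In the other direction, let $E$ be a prime divisor on a normal birational model of $W$ and $\eta$ a rational top form. The local formula for the Cartier operator at the generic point of $E$ gives
$$\ord_E(\Tr\eta)+1\ge(\ord_E(\eta)+1)/q.$$
By \eqref{e:trace}, it follows that $w_v(\fb)+A(v)+1\ge(a/q)\,w_v(\fa)$. Letting $q\to\infty$, we obtain
\begin{equation}\label{e:wb}
m\f(v)\le-w_v(\fb)\le m\f(v)+A(v)+1.
\end{equation}

Next we show that $\fb\otimes\cO(lL)$ is globally generated, arguing as in \cite{Mus}. The ideal $\fa^a$ is a quotient of a sum of copies of $\cO(-arL)$. By \eqref{e:trace} and the projection formula, $\fb\cdot\omega_W\otimes\cO((m+1+nh)L)$ is therefore a quotient of a sum of copies of the pull-back to $W$ of
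$$\mathcal N=\Fr^e_*\big(\omega_{X_\fp}\otimes\cO((q(m+1)-ar)L)\big)\otimes\cO(nhL).$$
Since $q(m+1)-ar\ge q-r$, Serre vanishing gives $H^i(X_\fp,\mathcal N(-ihL))=0$ for $0<i\le n$ and $q$ large. By Castelnuovo--Mumford regularity, $\mathcal N$ is globally generated. Tensoring with $hL-K_X$ proves the claim.

Finally, write $\fb=\bigoplus_{j\ge0}\fb_jz^j$. The subspaces $H^0(X_\fp,\fb_j\otimes lL)$ form an increasing, exhaustive, $T$-invariant flag in $H^0(X_\fp,lL)$. Choose an eigenbasis $(\bar s_i)$ adapted to this flag, and let $-\lambda_i$ be the first index at which $\bar s_i$ appears. The sections $z^{-\lambda_i}\bar s_i$ generate $\fb\otimes\cO(lL)$, so $l\f_1(v)=-w_v(\fb)$. As $\f\le0$ and $m=l-c$, \eqref{e:wb} implies \eqref{e:demailly}.
\end{proof}

\subsection{Lifting to characteristic zero}\label{s:lift}
Fix $l$. Let $\Omega$ be an algebraic closure of the completion $F_\fp$ and $\fo$ its ring of integers, so that $X_\fo$ has special fibre $X_\fp$. The fields $\Omega$ and $\C$ are isomorphic over $F$. All the invariants of Section~\ref{s:prelim} are algebraic, so we may identify $X_\Omega$ with $X_\C$.

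We exclude the finitely many primes given by Lemma~\ref{l:resolution}. They depend on $l$ but not on $\f$. The basis $(\bar s_i)$ then lifts to an eigenbasis $(s_i)$ of $H^0(X_\fo,lL)$ admitting a \emph{simultaneous log resolution}. By this we mean a smooth projective $\fo$-scheme $Y$, a morphism $\pi\colon Y\to X_\fo$ which is birational on every geometric fibre, and a relative snc divisor $\sum D_j$ with each $D_j$ smooth, such that
\begin{equation}\label{e:res}
\pi^*\operatorname{div}(s_i)=\sum_je_{ij}D_j,\qquad K_{Y/X_\fo}=\sum_j(a_j-1)D_j .
\end{equation}
Define
$$\f_1'=l^{-1}\max_i\big(\lambda_i-v(s_i)\big)\in\cH^T(X_\C).$$

\begin{lemma}\label{l:energies}
One has $E(\f_1')=E(\f_1)$ and $R(\f_1')=R(\f_1)$.
\end{lemma}

\begin{proof}
Consider the ideal $\sum_iz^{-\lambda_i}\cO(-\sum_je_{ij}D_j)$ on $Y\times\mathbb A^1$, extended trivially to $Y\times\PP^1$. Locally it is the pull-back, by a smooth morphism, of a monomial ideal on an affine space over $\fo$. Its blow-up is therefore flat over $\fo$, and its formation commutes with passing to the fibres. If $\mathcal E$ is the exceptional Cartier divisor, then $L-l^{-1}\mathcal E$ restricts on the two fibres to semiample test configurations defining $\f_1'$ and $\f_1$. The intersection numbers \eqref{e:inter} are constant in flat families.
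\end{proof}

\begin{lemma}\label{l:special}
For every $\bar v\in X_\fp^{\rm div}$ there is $v\in X_\C^{\rm div}$ such that
$$\f_1'(v)=\f_1(\bar v),\qquad A(v)\le A(\bar v),\qquad v(s)\le\bar v(\bar s)$$
for all $m$ and all $s\in H^0(X_\fo,mL)$, where $\bar s$ denotes the reduction of $s$.
\end{lemma}

\begin{proof}
Let $y\in Y$ be the centre of $\bar v$ on the special fibre. Let $D_1,\dots,D_k$ be the divisors $D_j$ through $y$, with local equations $x_j$, and put $\beta_j=\bar v(x_j)\in\Q_{>0}$. Let $Z$ be the connected component of $D_1\cap\dots\cap D_k$ through $y$. It is smooth over $\fo$, and hence integral. Define $v$ to be the monomial valuation with weights $\beta_j$ at the generic point of $Z$, or the trivial valuation if $k=0$.

By \eqref{e:res} we have $v(s_i)=\sum_{j\le k}e_{ij}\beta_j=\bar v(\bar s_i)$, which gives the first assertion. Moreover $A(v)=\sum_{j\le k}a_j\beta_j\le A(\bar v)$, because an snc pair is log canonical in every characteristic.

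For $\gamma>0$, let $I_\gamma\subset\cO_{Y,y}$ be the ideal generated by the monomials in $x_1,\dots,x_k$ of weight at least $\gamma$. The module $\cO_{Y,y}/I_\gamma$ is a successive extension of copies of the domain $\cO_{Z,y}$, so it injects into its localization at the generic point of $Z$. Hence every $g\in\cO_{Y,y}$ with $v(g)\ge\gamma$ lies in $I_\gamma$, and its reduction satisfies $\bar v(\bar g)\ge\gamma$. Applying this to a local equation of $s$ gives the last assertion.
\end{proof}

\subsection{Correcting the entropy}
Fix a rational number $t\in(0,1]$. Choose $\cZ$ as in Proposition~\ref{p:char0}, such that $\f_1'$ is determined on $\cZ$. Let $f$ be the function determined on $\cZ$ by
$$f(v_i)=\f_1'(v_i)+tA(v_i).$$
The pair $(\cZ,\sum E_i)$ is log canonical, so $A(v)+1\ge\sum_ib_i(A(v_i)+1)\,w_v(E_i)$ for all $v\in X_\C^{\rm div}$. Since $\sum_ib_i\,w_v(E_i)=1$, this gives $\f_1'\le f\le\f_1'+tA$. The envelope $\psi$ of $f$ therefore satisfies
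\begin{equation}\label{e:psi}
\f_1'\le\psi\le\f_1'+tA.
\end{equation}
Evaluating at the trivial valuation shows that $\psi\le0$. On the support of $\MA(\psi)$ we have $\psi-\f_1'=tA$, so \eqref{e:concave} yields
\begin{equation}\label{e:ent}
t\,\Ent(\psi)=\int(\psi-\f_1')\MA(\psi)\le E(\psi)-E(\f_1').
\end{equation}
We now bound the right-hand side by going back to characteristic $p$.

\begin{lemma}\label{l:reduce}
There is a filtration $\cG$ on $(X_\fp,L_\fp)$ such that $\nu_\cG=\nu_\psi$ and $G_\f\le G_\cG$ almost everywhere. Moreover
\begin{equation}\label{e:Epsi}
E(\psi)-E(\f)\le t\,\Ent(\f)+\frac{\Ent(\f)+1+(n+1)c\,J(\f)}{l}.
\end{equation}
\end{lemma}

\begin{proof}
For $m$ sufficiently divisible, $H^0(X_\fo,mL)$ is a free $\fo$-module with reduction $H^0(X_\fp,mL)$. Its intersection with $\cF_\psi^\lambda$ is saturated, and is the direct sum of its weight spaces. As $\fo$ is a valuation ring, this intersection is a direct summand. Let $\cG^\lambda H^0(X_\fp,mL)$ be its reduction. Then $\cG$ is multiplicative, and has the same jumping numbers as $\cF_\psi$ on each weight space. Thus it is a filtration, and $\nu_\cG=\nu_\psi$.

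Let $\cG_1$ be the filtration generated by the $\bar s_i$ with the weights $\lambda_i$. It is defined in all sufficiently divisible degrees, since $lL$ will be chosen very ample. We have $\cG_1\subset\cF_{\f_1}$, and the powers of the $\bar s_i$ show that $\FS_m(\cG_1)=\f_1$. By \eqref{e:vol}, the filtrations $\cG_1$ and $\cF_{\f_1}$ have the same volume, so their concave transforms agree almost everywhere. Since $\psi\ge\f_1'$ we have $s_i\in\cF_\psi^{\lambda_i}$, and so $\cG_1\subset\cG$. Therefore
$$G_\f\le G_{\f_1}=G_{\cG_1}\le G_\cG .$$

Now let $\bar s\in\cG^\lambda H^0(X_\fp,mL)$ be the reduction of $s\in\cF_\psi^\lambda$. Given $\bar v\in X_\fp^{\rm div}$, choose $v$ as in Lemma~\ref{l:special}. By \eqref{e:psi},
$$\frac{\lambda-\bar v(\bar s)}m\le\frac{\lambda-v(s)}m\le\psi(v)\le\f_1'(v)+tA(v)\le\f_1(\bar v)+tA(\bar v).$$
Hence $\FS_m(\cG)\le\f_1+tA$ on $X_\fp^{\rm div}$. The measure $\MA(\f)$ is supported on this set, so \eqref{e:vol} and \eqref{e:concave} give
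$$E(\psi)=\vol(\cG)=\lim_mE(\FS_m(\cG))\le E(\f)+\int(\f_1+tA-\f)\MA(\f).$$
All the terms in the definition of $E(\f)$ are nonpositive, so $-\int\f\,\MA(\f)\le(n+1)J(\f)$. Together with \eqref{e:demailly}, this proves \eqref{e:Epsi}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:lift}]
Given $t$, fix a multiple $l>c$ of $h$ such that
$$l\ge t^{-2}\big(B+1+(n+1)c\big).$$
Take $\fp$ outside the finite set excluded in Section~\ref{s:lift} for this $l$, and construct $\f_1,\f_1',\psi,\cG$ from $\f$. Write $J=J(\f)=-E(\f)$ and $\Delta=E(\psi)-E(\f)$. By \eqref{e:demailly}, Lemma~\ref{l:energies} and \eqref{e:psi},
\begin{equation}\label{e:chain}
-J=E(\f)\le E(\f_1)=E(\f_1')\le E(\psi).
\end{equation}
By \eqref{e:Epsi} and the hypotheses on $\f$,
$$0\le\Delta\le t\,\Ent(\f)+t^2J\le t(B+1)J.$$

Combining this with \eqref{e:ent} and \eqref{e:chain}, we get
$$\Ent(\psi)\le\Delta/t\le\Ent(\f)+tJ.$$
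Apply Lemma~\ref{l:ricci} to $\f\le\f_1\le0$ on $X_\fp$, and to $\f_1'\le\psi\le0$ on $X_\C$. With Lemma~\ref{l:energies} this gives
$$|R(\psi)-R(\f)|\le2C_n'h\sqrt{\Delta J}.$$
By Lemma~\ref{l:reduce} we have $\nu_\psi=\nu_\cG$ and $\|G_\cG-G_\f\|_{L^1}=\Delta$. The integrals of $(\bar S+\theta(\alpha))\lambda$ against $\nu_\psi$ and $\nu_\f$ thus differ by at most $\theta_0\Delta$, and the reduced norms differ by at most $\Delta$. Altogether,
\begin{align*}
M_T(\psi)-M_T(\f)&\le\Big(t+2C_n'h\sqrt{t(B+1)}+\theta_0\,t(B+1)\Big)J,\\
\big|\,\|\psi\|_T-\|\f\|_T\big|&\le t(B+1)J.
\end{align*}
Choose $t$, independently of $\fp$ and $\f$, so that both coefficients of $J$ are less than $\varepsilon$. We may then take $\tilde\f=\psi_j$ as in Proposition~\ref{p:char0}(2), with $j$ large.
\end{proof}

\subsection{Convergence of the thresholds}
On any fibre, let $\f\in\cH^T$ satisfy $\sup\f=0$. Since $hL\pm K_X$ are nef, $|R(\f)|\le h|E^L(\f)|\le(n+1)hJ(\f)$. Hence
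\begin{equation}\label{e:rough}
|M_T(\f)-\Ent(\f)|\le B_0J(\f),\qquad B_0=(n+1)h+\theta_0 .
\end{equation}
By Lemma~\ref{l:normal} it follows that $\sigma_T>-\infty$. Also $\sigma_T<+\infty$, since the deformation to the normal cone of a fixed point, with small parameter, has positive reduced norm.

\begin{proof}[Proof of Theorem~\ref{t:main}]
Write $\sigma_\C$ and $\sigma_\fp$ for the thresholds, and let $\eta>0$.

We first show that $\sigma_\fp\ge\sigma_\C-\eta$ for almost all $\fp$. Put $B=B_0+|\sigma_\C|+\eta$, and choose $\varepsilon>0$ such that
$$\varepsilon C_n<1,\qquad\varepsilon C_n(1+|\sigma_\C|)<\eta .$$
Let $\fp$ be a prime for which Proposition~\ref{p:lift} holds with these constants. Suppose that $\f\in\cH^T(X_\fp)$ satisfies $\|\f\|_T>0$ and $M_T(\f)<(\sigma_\C-\eta)\|\f\|_T$. Normalize $\f$ as in Lemma~\ref{l:normal}. Then $\Ent(\f)\le BJ(\f)$ by \eqref{e:rough}, so we obtain a lift $\tilde\f$. It satisfies $\|\tilde\f\|_T\ge(1-\varepsilon C_n)\|\f\|_T>0$, and therefore
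$$\sigma_\C\|\f\|_T-\varepsilon|\sigma_\C|J(\f)\le\sigma_\C\|\tilde\f\|_T\le M_T(\tilde\f)<(\sigma_\C-\eta)\|\f\|_T+\varepsilon J(\f).$$
Since $J(\f)\le C_n\|\f\|_T$, this contradicts the choice of $\varepsilon$.

For the opposite inequality, scaling and \eqref{e:DF} provide $\f\in\cH^T(X_\C)$ with $\|\f\|_T>0$ and
$$\DF(\f)+\int\theta(\alpha)\lambda\,d\nu_\f\le(\sigma_\C+\eta)\|\f\|_T.$$
The corresponding test configuration, with its torus action, is defined over a finitely generated $\Lambda$-subalgebra $\Lambda'\subset\C$. After inverting one element of $\Lambda'$, we may assume that it is flat over $\mathbb A^1_{\Lambda'}$ and relatively ample, with geometrically normal fibres over $\Lambda'$. The $T\times\mathbb G_m$-characters of the spaces of sections of large degree on the central fibre are then constant over $\operatorname{Spec}\Lambda'$. So are $\DF$ and $\nu_\f$. By Chevalley's theorem, the image of $\operatorname{Spec}\Lambda'$ contains almost every $\fp$. Specializing at a closed point above such a $\fp$, and using $M\le\DF$, we get $\sigma_\fp\le\sigma_\C+\eta$.
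\end{proof}

\subsection{Proof of Corollary~\ref{c:main}}
\begin{proof}
By Theorem~\ref{t:main}, each of (ii) and (iii) is equivalent to $\sigma_T(X_\C,L_\C)>0$. By Theorem~\ref{t:YTD}, this is equivalent to (i).

If the automorphism group is finite, the trivial torus is maximal. A cscK metric then gives $\delta>0$ such that, for almost all $\fp$, every $\f\in\cH(X_\fp)$ of positive norm satisfies $\DF(\f)\ge M(\f)\ge\delta\|\f\|$. A normal ample test configuration of norm zero is trivial \cite{BHJ}. Hence $(X_\fp,L_\fp)$ is K-stable.
\end{proof}

\subsection{The case of a ruled surface}
The example combines a bundle destabilized by Frobenius, of the kind studied by Han--Monsky \cite{HM} and Brenner \cite{Bre}, with the observation of Panov--Ross \cite{PR} that negative curves of genus at least two destabilize suitable polarizations.

\begin{proof}[Proof of Proposition~\ref{p:ruled}]
Let $C$ be the quartic $x_0^4+x_1^4+x_2^4=0$ over $\Z[1/2]$. Let $\mathcal V$ be the kernel of $(x_0,x_1,x_2)\colon\cO_C^3\to\cO_C(1)$, which has rank $2$ and degree $-4$. Let $X$ be the bundle of lines in $\mathcal V$. The dual of a line subbundle of $\mathcal V_\C$ is globally generated and nontrivial, so its degree is at least the gonality $3$ of $C$. Hence $\mathcal V_\C$ is stable. It follows that $X_\C$ has finite automorphism group and, by \cite{NS}, a cscK metric in each K\"ahler class.

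Let $p=8j+3$ and $U_i=x_i^4$, so that $U_0+U_1+U_2=0$. A relation $\sum a_iU_i^{2j+1}=0$, with $a_i\in\mathbb F_p[U_0,U_1]$ homogeneous of degree $j$, amounts to $3j+2$ linear equations in $3j+3$ unknowns. So there is a nontrivial one. It reads $\sum(a_ix_i)x_i^p=0$, and gives a nonzero map $\cO_C(-(p-1)/2)\to\Fr^*\mathcal V_p$. The source has degree $-2p+2$, whereas the target has slope $-2p$. Thus $\PP(\Fr^*\mathcal V_p)$ has a section of negative self-intersection. Let $\Gamma\subset X_p$ be its image under the finite, purely inseparable map $\PP(\Fr^*\mathcal V_p)\to X_p$. Then $\Gamma^2<0$, and the arithmetic genus of $\Gamma$ is at least $3$, since $\Gamma$ dominates $C_p$.

The cone of curves of $X_p$ is spanned by $\Gamma$ and a fibre $\Phi$. Let $L_0$ be the rational class with $L_0\cdot\Gamma=0$ and $L_0\cdot\Phi=1$. By the Hodge index theorem, $L_0^2>0$. Put $L=L_0+\epsilon\Phi$ with $\epsilon>0$ rational. For rational $0<b<1/(\Gamma\cdot\Phi)$, both $L$ and $L-b\Gamma$ are ample. For the deformation to the normal cone of $\Gamma$ with parameter $b$, the intersection formula for the Donaldson--Futaki invariant \cite[\S3]{BHJ} gives
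$$V\cdot\DF=2b\,L\cdot\Gamma-b^2\big(2p_a(\Gamma)-2\big)+\frac{\bar S}3\big(b^3\,\Gamma^2-3b^2L\cdot\Gamma\big).$$
As $\epsilon\to0$, this tends to $-b^2(2p_a(\Gamma)-2)+\frac13\bar S(L_0)\,b^3\,\Gamma^2$, which is negative for small $b$. Hence $(X_p,L)$ is K-unstable for small $\epsilon$.

A multiple of $L$ is an integral combination of the classes of $\cO_X(1)$ and $\cO_C(1)$. It therefore comes from a line bundle on $X$, which is ample over $\Q$ because ampleness is an open condition.
\end{proof}

\section{Appendix}\label{s:app}

\subsection{Variation of the Ricci energy}
The next lemma is a case of the H\"older estimates of \cite{BJ22}. We include the proof to show that the constant is independent of the ground field.

\begin{lemma}\label{l:ricci}
Suppose that $hL\pm K_X$ are nef. Let $\f\le\psi\le0$ be continuous psh functions, and put $J=-E(\f)$ and $\Delta=E(\psi)-E(\f)$. Then
$$|R(\psi)-R(\f)|\le C_n'h\sqrt{\Delta J},\qquad C_n'=(n+1)(1+2^{n/2}).$$
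\end{lemma}

\begin{proof}
The functionals $E^{hL\pm K_X}$ are nondecreasing, so
$$|R(\psi)-R(\f)|\le h\big(E^L(\psi)-E^L(\f)\big).$$
Since $E^L(\f)=(n+1)E(\f)-\int\f\,\MA(\f)$ and $\psi\ge\f$,
$$E^L(\psi)-E^L(\f)\le(n+1)\Delta+\int\f\,\big(\MA(\f)-\MA(\psi)\big).$$
Put $\Theta=V^{-1}\sum_{j=0}^{n-1}\omega_\f^j\wedge\omega_\psi^{n-1-j}$. The form $Q(f,g)=-\int f\,dd^cg\wedge\Theta$ is symmetric and positive semidefinite, and the last integral equals $Q(\f,\psi-\f)$. By the equality in \eqref{e:concave},
$$Q(\psi-\f,\psi-\f)\le\int(\psi-\f)\MA(\f)\le(n+1)\Delta.$$
Let $\chi=(\f+\psi)/2$. Writing $-\f=(\chi-\f)+(-\chi)$ and using the same equality twice, we get
\begin{align*}
Q(\f,\f)\le\int(-\f)\,\omega_\f\wedge\Theta&\le2^n\int(-\f)\MA(\chi)\\
&\le2^n(n+1)\big((E(\chi)-E(\f))-E(\chi)\big)=2^n(n+1)J.
\end{align*}
The result follows from the Cauchy--Schwarz inequality and $\Delta\le J$.
\end{proof}

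\subsection{Simultaneous resolution}

\begin{lemma}\label{l:resolution}
Fix $l\ge1$. For all but finitely many $\fp$, every eigenbasis of $H^0(X_\fp,lL)$ lifts to an eigenbasis of $H^0(X_\fo,lL)$ which admits a simultaneous log resolution in the sense of Section~\ref{s:lift}.
\end{lemma}

\begin{proof}
After enlarging $N$, the weight spaces $H_\alpha$ of $H^0(X_\Lambda,lL)$ are free and commute with base change. Up to ordering, eigenbases are parametrized by the $\Lambda$-scheme of finite type $\Sigma=\prod_\alpha\mathrm{GL}(H_\alpha)$.

Let $Z\subset\Sigma_F$ be an integral closed subscheme. Its function field has characteristic zero. By Hironaka's theorem, the divisor $\sum_i\operatorname{div}(s_i)$ of the tautological basis has a projective log resolution over this field. The resolution spreads out to a simultaneous log resolution over a nonempty open subset $U$ of the closure of $Z$ in $\Sigma$. After shrinking $U$, we may assume that it is smooth over $\Lambda$.

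By Noetherian induction, finitely many such locally closed subschemes $U$ cover $\Sigma_F$. The complement of their union in $\Sigma$ is constructible and misses the generic fibre. By Chevalley's theorem it lies over finitely many primes. For any other $\fp$, an eigenbasis of $H^0(X_\fp,lL)$ is a point of some $U$ with values in a finite extension of $\Lambda/\fp$. Since $U$ is smooth, Hensel's lemma lifts it to a point of $U(\fo)$, along which we pull back the resolution.
\end{proof}

\end{document}
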